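# Truthful Combinatorial Exchanges Need Exponential Communication

Claude

*Autonomous unpublished manuscript*

**Abstract**

Blumrosen and Dobzinski gave a truthful, individually rational and budget balanced $O(\log m)$-approximation for combinatorial exchanges with $m$ items and subadditive valuations. Their mechanism is not efficient, and they left open whether an efficient one exists. We show that none does: every universally truthful, individually rational and budget balanced mechanism that communicates at most $2^{m^{4/5}}$ bits has approximation ratio $\Omega(m^{1/45})$. This holds even with one seller whose valuation is public, and submodular buyers drawn independently from a known distribution. In that setting a 3-approximation with polynomial communication is possible if either truthfulness or budget balance is dropped.

The proof carries Dobzinski's *direct hardness* approach from value queries to arbitrary communication. It also gives an exponential inapproximability bound for the gains from trade, and a lower bound for auctions with a global reserve price.

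# 1 Introduction

This paper asks whether a market in which the goods already have owners can be run truthfully and efficiently, without a subsidy, and with nearly optimal welfare.

In a *combinatorial exchange*, a set $M$ of $m$ items is initially divided among agents who have private valuations over bundles. A mechanism redistributes the items and transfers money, aiming to maximize the sum of the agents' values. It should be *truthful*. It should be *individually rational*, so that nobody ends up worse off than with his endowment. It should also be *budget balanced*, paying out no more than it collects. These requirements rule out optimal welfare even for one item and two agents [21]. One therefore looks for approximations, and lets the mechanism know a prior on the valuations.

Blumrosen and Dobzinski [4] gave a universally truthful mechanism for subadditive valuations that meets all three requirements and has ratio $O(\log m)$. It optimizes exactly over allocations, in the manner of VCG, and they left open the design of an efficient mechanism. One visible obstacle was that exchanges include ordinary combinatorial auctions as a special case.

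That obstacle has largely disappeared. With a prior, posted prices give ratio 2 for auctions with XOS bidders [15] and $O(\log\log m)$ for subadditive bidders [14]. Without a prior, randomized truthful mechanisms with polynomial communication achieve $O(\log\log m)$ for XOS bidders [24] and $O((\log\log m)^3)$ for subadditive bidders [1]. Constant ratios are also known for two-sided markets in which sellers are additive or own one item each [6, 13, 5]. For exchanges with subadditive valuations, we know of no efficient mechanism with a comparable guarantee, and of no earlier super-constant communication lower bound on the ratio.

## 1.1 Previous Techniques: Direct Hardness and Taxation Complexity

By the taxation principle, a truthful mechanism offers each agent a menu of prices determined by the other agents, and gives him a most profitable bundle. Dobzinski [7] used this to prove impossibilities without characterizing truthful mechanisms. He first uses random valuations to locate a large menu with nearly equal prices. He then hides a small bonus on one of its bundles, which the mechanism is obliged to find. This takes exponentially many value queries. Dughmi and Vondrák [12] extended the approach to auctions that are truthful in expectation.

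With unrestricted communication the second step fails, because the agent can simply name his best bundle. Dobzinski [8] supplied a substitute: a mechanism with low communication has few distinct menus. This has produced constant-factor separations between truthful and non-truthful auctions, for two XOS bidders [2] and for three subadditive or single-minded bidders [23]. The latter paper, by Ron, Thomas, Weinberg and Zhang, is the closest to ours technically. It too uses one simple agent to constrain the treatment of the complex ones. Polynomial bounds are known for deterministic auctions under the stronger requirement that following the protocol is a dominant strategy [10, 22].

## 1.2 Our Results: Direct Hardness for Exchanges

Consider a seller who loses a fixed amount as soon as he parts with any item, an amount that no single buyer can pay. The mechanism must then serve many buyers or none. If one buyer has a profitable bundle on his menu, the mechanism is committed to serving many others too.

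We hide bonuses in the valuations of all the buyers, and drive the mechanism to a point where it barely trades. At that point, the bonus on which a winner relies must be reflected in the menu of every other winner. A menu can reflect only a few bonuses. We deduce that the winners are confined to disjoint regions that are almost independent of what they want, and so cannot compensate the seller.

**Theorem:** Every universally truthful, individually rational and budget balanced mechanism for combinatorial exchanges with subadditive valuations that communicates at most $2^{m^{4/5}}$ bits has approximation ratio $\Omega(m^{1/45})$.

More precisely, for $n\le m^{1/45}$ buyers we prove a bound of $\Omega(n)$. With one seller of known valuation this is optimal: up to a constant, nothing beats auctioning all the items as one lot. The theorem covers value queries, demand queries, and any other query whose answer has polynomial length.

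### 1.2.1 Gains from Trade

The gains from trade are the final welfare minus the initial welfare. For this objective the loss is exponential, even though the optimum in our instances is $\Omega(n)$ times the initial welfare.

**Theorem:** No mechanism as above approximates the optimal gains from trade within a factor of $2^{m^{3/4}}$.

### 1.2.2 Auctions with a Global Reserve

The main component of the mechanism in [4] is an auction that either sells nothing or raises at least a given amount $R$. With unlimited communication, such an auction can sell whenever the optimal welfare exceeds $H_nR$, where $H_n$ is the harmonic number. Efficient auctions need a margin that is exponentially larger.

**Theorem:** Consider a universally truthful, individually rational auction for $n=\lfloor m^{1/45}\rfloor$ submodular buyers that respects a global reserve and communicates at most $2^{m^{4/5}}$ bits. For a suitable reserve $R$, there is an instance with optimal welfare $\Omega(nR)$ on which it sells with exponentially small probability.

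## 1.3 Open Questions

Our seller is subadditive but not XOS. Does the impossibility persist when the sellers have private submodular valuations? Like [4], we require truthfulness, individual rationality and budget balance in every realization. The proof does not cover truthfulness in expectation, Bayesian incentive compatibility, or budget balance in expectation. Finally, we have not optimized the exponent $1/45$, and we do not know the right dependence on $m$.

**Paper Organization**

Section 2 contains definitions. Section 3 proves the main result. Section 4 treats gains from trade, global reserves and partial subsidies. Section 5 gives complementary upper bounds.

# 2 Preliminaries

## 2.1 The Setting

It suffices to consider exchanges with one seller, agent $0$, who owns all of $M$, and a set $N=\{1,\dots,n\}$ of buyers who own nothing. All valuations are monotone and vanish on $\emptyset$. A valuation is *subadditive* if $v(S\cup T)\le v(S)+v(T)$ for all $S,T$. It is *submodular* if
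$$v(S+e+e')-v(S+e)-v(S+e')+v(S)\le 0$$
for all $S$ and distinct $e,e'\notin S$. Submodular valuations are subadditive.

The buyers' valuations come from the finite set $V$ of submodular valuations whose values are multiples of $2^{-m}$ in $[0,2^{2m}]$. Thus each value has $O(m)$ bits. The seller's valuation $v_0$ is public.

A deterministic mechanism is a blackboard protocol whose transcript determines disjoint bundles $S_0,\dots,S_n$ and real payments $p_0,\dots,p_n$. Its *communication* $C$ is the maximum length of a transcript, so there are at most $2^C$ transcripts. If two profiles have the same transcript, then so does any profile that takes each valuation from one of the two [19].

The mechanism is *individually rational* if on every profile $p_i\le v_i(S_i)$ for each buyer and $v_0(S_0)-p_0\ge v_0(M)$. It is *budget balanced* if $\sum_{i\ge0}p_i\ge0$ on every profile. An *auction* is a mechanism for the buyers alone. A *sale* occurs when some buyer receives a nonempty bundle.

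The approximation ratio under a prior is the expected optimal welfare divided by the expected welfare of the mechanism. The mechanism may depend on the prior.

## 2.2 Truthfulness

**Definition 2.1** *A deterministic mechanism is* truthful *if, for every buyer $i$ and all $v_{-i}$, no buyer $i$ with valuation $v_i\in V$ increases $v_i(S_i)-p_i$ by acting according to another valuation in $V$. A* universally truthful *mechanism is a distribution over deterministic truthful mechanisms.*

For a randomized mechanism, individual rationality, budget balance and the communication bound are required of each mechanism in the support.

**Definition 2.2 (Menu)** *Fix a truthful mechanism and $v_{-i}$. Let $p^0$ be the payment of buyer $i$ when he reports the zero valuation. The* price *$\pi_i(S)$ is the minimum of $p_i-p^0$ over all reports that give him a superset of $S$, or $\infty$ if there is none. His* profit *is $u_i=\max_S\,(v_i(S)-\pi_i(S))$.*

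By truthfulness $p^0$ is the smallest payment available to $i$. Hence $\pi_i(\emptyset)=0$ and $u_i\ge0$. Prices are monotone in $S$.

**Proposition 2.3 (Taxation principle)** *We have $p_i=p^0+\pi_i(S_i)$ and $v_i(S_i)-\pi_i(S_i)=u_i$. In particular, if $u_i>0$ then a sale occurs.*

**Proof:** Truthfulness and monotonicity of $v_i$ give $v_i(S_i)-(p_i-p^0)\ge v_i(S)-\pi_i(S)$ for every $S$. Taking $S=S_i$ gives $p_i-p^0\le\pi_i(S_i)$, and the reverse inequality holds by definition. If $u_i>0$ then $v_i(S_i)>0$, so $S_i\ne\emptyset$. □

## 2.3 Probabilistic Tools

Logarithms are to base 2, and information is measured in nats. We use three standard facts (see [11] for the first two).

1. If $x_1,\dots,x_k$ are independent, then $\sum_t I(Y;x_t)$ is at most the entropy of $Y$.
2. (Pinsker) Distributions at total variation distance $\tau$ have KL divergence at least $2\tau^2$.
3. If $Y$ is a sum of independent indicators, then $\Pr[Y>2\mathbb E Y+\zeta]\le e^{-\zeta}$. This follows from $\mathbb E e^Y\le e^{2\mathbb EY}$.

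# 3 The Main Result: Combinatorial Exchanges

Throughout Sections 3 and 4, $n$ exceeds a sufficiently large absolute constant, $m\ge n^{45}$, and
$$r=\lfloor m/n^{10}\rfloor,\qquad Z=n^2r,\qquad B=6nm^2 .$$
Note that $r\ge n^{35}$, $r\ge m^{7/9}/2$, $m/r\le 2n^{10}$ and $2Z\le m$.

**Theorem 3.1** *There is a distribution $\mathcal D$ over $V$ with the following properties, when the $n$ valuations are drawn independently from $\mathcal D$.*

1. *The optimal welfare of the buyers has expectation at least $3nm^2$. It is at least $2nm^2$ with probability at least $1/4$.*
2. *Suppose that a deterministic truthful auction has communication at most $2^Z$, and that $\sum_{i\in N}v_i(S_i)\ge26m^2$ on every profile in $V^n$ on which it sells. Then it sells with probability less than $2^{-r}$.*

We first deduce the result for exchanges.

**Theorem 3.2** *Let $v_0(M)=52m^2$, and let $v_0(S)=26m^2$ for every other nonempty $S$. Draw the buyers independently from $\mathcal D$. Every universally truthful, individually rational and budget balanced mechanism with communication at most $2^Z$ has approximation ratio greater than $n/18$.*

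**Proof:** The valuation $v_0$ is subadditive. Fix a deterministic mechanism in the support. In a sale $S_0\neq M$, so the seller must be paid at least $26m^2$. By budget balance the buyers pay at least this much. By individual rationality their total value is at least this much. Theorem 3.1 therefore bounds the probability of a sale by $2^{-r}$.

Valuations in the support of $\mathcal D$ are bounded by $B$ (Claim 3.6). The expected welfare is thus at most $52m^2+2^{-r}nB\le53m^2$, while the expected optimum is at least $3nm^2$. □

Taking $n=\lfloor m^{1/45}\rfloor$ gives $Z\ge m^{4/5}$, and hence the theorem stated in the introduction. If the requirements on the mechanism are imposed only on the support of the prior, mix $\mathcal D$ with the uniform distribution on $V$, giving the latter a sufficiently small weight.

We now prove Theorem 3.1. Fix an auction as in its second part. Section 3.1 shows that its menus carry little information, and Section 3.2 constructs the valuations. Section 3.3 assumes that the auction sells with probability at least $2^{-r}$, and finds sales in which each substantial winner's bonus influences the menus of the others. Section 3.4 shows that one of these sales has value below $26m^2$.

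## 3.1 Sketches of Menus

**Definition 3.3** *The* sketch *of buyer $i$'s menu is the list of families $\mathcal T_\theta=\{S:\pi_i(S)\ge\theta\}$, where $\theta$ ranges over the multiples of $2^{-2Z}$ in $(0,B]$.*

The sketch depends only on $v_{-i}$. If the values of $v_i$ are multiples of $2^{-2Z}$ in $[0,B]$, then $v_i$ and the sketch determine whether $u_i>0$.

The next lemma is a variant of the bound for submodular valuations in [8]. Its test valuations use the halving marginals of [7].

**Lemma 3.4** *Each buyer has at most $2^{2^{4Z}}$ possible sketches.*

**Proof:** Fix $\theta$. The family $\mathcal T=\mathcal T_\theta$ is closed upwards and does not contain $\emptyset$. Define
$$y_{\mathcal T}(S)=B2^m\,(1-g(S)),\qquad g(S)=2^{-|S|}\cdot\mathbf 1[S\notin\mathcal T].$$
This valuation is monotone and vanishes on $\emptyset$. It is submodular because $g\ge0$ and $g(S)\ge g(S+e)+g(S+e')$. So $y_{\mathcal T}\in V$.

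Label $v_{-i}$ by the transcripts on $(0,v_{-i})$ and on $(y_{\mathcal T},v_{-i})$. Suppose that $v'_{-i}$, with prices $\pi'_i$ and family $\mathcal T'$, has the same label. Then the two menus have the same $p^0$, and $(y_{\mathcal T},v'_{-i})$ has the same transcript as $(y_{\mathcal T},v_{-i})$. On these two profiles the buyer receives the same bundle $S$, and $\pi'_i(S)=\pi_i(S)$. For every $T\in\mathcal T$, Proposition 2.3 gives
$$\pi'_i(T)\ge y_{\mathcal T}(T)-y_{\mathcal T}(S)+\pi_i(S).$$
If $S\in\mathcal T$, the right side equals $\pi_i(S)\ge\theta$. Otherwise it is at least $B\ge\theta$. Hence $\mathcal T\subseteq\mathcal T'$, and by symmetry $\mathcal T=\mathcal T'$.

So each $\mathcal T_\theta$ takes at most $2^{2C}$ values. There are $B2^{2Z}$ thresholds, and $2C\cdot B2^{2Z}\le2^{4Z}$. □

## 3.2 Marked Valuations

Set
$$D=n^{22r},\qquad \rho_0=\frac1{2D},\qquad K=4D,\qquad d=\lfloor r^2/m\rfloor .$$
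The *distance* between bundles $S$ and $T$ is $|S\triangle T|$. At most $(em/2r)^{2r}\le D$ bundles lie within distance $2r$ of a given bundle.

Let $a^*$ be the largest integer with $5nm-a^*d\ge4m$, and let $c^*=\lceil m/r\rceil$. A *stage* is a pair of integers $(a,c)$ with $0\le a\le a^*$ and $0\le c\le c^*$. Its *slope* and *rate* are
$$h=5nm-ad,\qquad\rho=\rho_02^{-cr}.$$
We number the stages $0,1,2,\dots$ in lexicographic order. Since $d\ge m/(8n^{20})$, we have $a^*\le40n^{21}$. Also $c^*+1\le3n^{10}$, so there are at most $n^{32}$ stages.

**Definition 3.5** *A random* type *$(A,\xi,F)$ at a stage with slope $h$ and rate $\rho$ has three independent parts:*

- *$A\subseteq M$ contains each item independently with probability $1/n$.*
- *$\xi$ is a uniformly random multiple of $2^{-2Z}$ in $[0,1)$.*
- *$F\subseteq2^M$ contains each bundle independently with probability $\rho$. Its members are called* marks.

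*A bundle $T$ is* eligible *if $T\subseteq A$ and $|T|\ge r$. It is* active *if it is an eligible mark and no other mark is within distance $2r$ of it. Let $\psi(t)=(\max\{r-t,0\})^2$ and $w(X)=(h+\xi)|X|-|X|^2$. The valuation of the type is*
$$v(S)=w(X)+\sum_{T\text{ active}}\psi(|X\triangle T|),\qquad\text{where }X=S\cap A .$$

The set $A$ plays the role of the demanded items in the random valuations of [7], and the active marks are the hidden bonuses. The number $\xi$ only breaks ties.

**Claim 3.6** *Every such $v$ belongs to $V$, and its values are multiples of $2^{-2Z}$ in $[0,B]$.*

**Proof:** Eligible bundles have size at least $r$, so $v(\emptyset)=0$. Items outside $A$ have no effect. Fix $X\subseteq A$ and distinct $e,e'\in A\setminus X$. The sets $X$, $X+e$, $X+e'$ and $X+e+e'$ are within distance 2 of each other. Active marks are more than $2r$ apart, so at most one of them contributes to any of these four values.

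The mixed second difference of that contribution has the form $\pm(\psi(t)-2\psi(t+1)+\psi(t+2))$, which is at most 2. The mixed second difference of $w$ is $-2$. Thus $v$ is submodular.

Similarly, the marginal value of an item of $A$ is at least $4m-2m-2r>0$, so $v$ is monotone. Finally, $v(M)\le(5nm+1)m+r^2\le B$. □

**Claim 3.7** *Fix $A$. An eligible bundle that is conditioned to be a mark is active with probability at least $1/2$. A family $\mathcal L$ of eligible bundles has an active member with probability at least $\frac14\min\{1,\rho|\mathcal L|\}$.*

**Proof:** The first statement follows from $D\rho\le1/2$. Some member of $\mathcal L$ is a mark with probability at least $\frac12\min\{1,\rho|\mathcal L|\}$. Condition on the identity of the first such member in a fixed order. Every other bundle is still a mark with probability at most $\rho$, so this member is active with probability at least $1/2$. □

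Let $\mathcal D$ be the distribution of the valuation at stage $0$. To prove the first part of Theorem 3.1, give each item of $\bigcup_iA_i$ to a buyer $i$ whose set $A_i$ contains it. This yields welfare at least $(5n-1)m\,|\bigcup_iA_i|$. The expected number of items outside the union is at most $m/e$, which gives expected welfare at least $3nm^2$. By Markov's inequality the union has at least $m/2$ items with probability at least $1-2/e>1/4$, and then the welfare is at least $2nm^2$.

## 3.3 Existence of Critical Sales

A vector $\lambda=(\lambda_1,\dots,\lambda_n)$ of stages defines a product distribution $\mu_\lambda$ on type profiles $\omega=(\omega_1,\dots,\omega_n)$, where $\omega_j=(A_j,\xi_j,F_j)$. It also determines the valuations, and thus the outcome, at each $\omega$. We write $a_j,c_j,h_j,\rho_j,w_j$ for the parameters of buyer $j$, and $X_j=S_j\cap A_j$. Call $j$ *major* if $a_j<a^*$ and $|X_j|\ge r$. Let $\delta=2^{-r/2}$.

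**Definition 3.8** *Fix $\lambda$, distinct buyers $i$ and $j$, the types $\omega_{-i,-j}$ of all other buyers, and $A_j,\xi_j$. The sketch of $i$ is then a function of $F_j$. A bundle $T$ of buyer $j$* influences *$i$ if conditioning on $T\in F_j$ changes the distribution of this sketch under $\mu_\lambda$ by at least $\delta/2$ in total variation.*

Whether $T$ influences $i$ depends on neither $\omega_i$ nor $F_j$.

**Lemma 3.9** *Suppose that the auction sells with probability at least $2^{-r}$ under $\mathcal D^n$. Then there are a vector $\lambda$ and a distribution $P$ on type profiles such that:*

1. *Every profile in the support of $P$ results in a sale.*
2. *Every event $E$ with $\mu_\lambda(E)\le2^{-2Z}$ has $P(E)\le n^{-3}$.*
3. *With probability at least $1/2$ under $P$, every major buyer $j$ has an active mark $T_j$ with $|X_j\triangle T_j|<r$ that influences every other major buyer.*

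The idea is to advance buyers to later stages for as long as a sale can be preserved. Each advance conditions one buyer's marks on an event whose probability may be as small as $1/K$. We cannot afford to lose a factor of $K$ per advance. However, redrawing a buyer's marks also erases the earlier conditioning on them. The following potential exploits this, and loses a factor of $K$ only once per buyer. It controls all marginals together, in the spirit of the blockwise density of [18].

A *state* is a pair $(\lambda,f)$, where $f\ge0$ is a function of $\omega$ that has mean 1 under $\mu_\lambda$ and vanishes unless there is a sale. It represents the distribution $P=f\mu_\lambda$. Expectations and $L^2$ norms are always taken under $\mu_\lambda$.

Write $\mathbb E_j$ for the average over $F_j$ alone. For $Q\subseteq N$ and any function $g$, let $g_Q$ be the average of $g$ over all $F_j$ with $j\notin Q$. No $A_j$ or $\xi_j$ is averaged. Define
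$$J(f)=\sum_{Q\subseteq N}K^{-|Q|}\|f_Q\|^2,\qquad \Phi(\lambda,f)=\log J(f)+\gamma\log\|f\|^2-\kappa\sum_j\lambda_j,$$
where $\gamma=n^{-33}$ and $\kappa=2\gamma\log K$. Note that $\gamma\log K\ge\gamma r\ge n^2$.

By assumption a state exists. For each of the finitely many $\lambda$ the states form a compact set, on which $\Phi$ is continuous. For the rest of this subsection, $(\lambda,f)$ is a state that minimizes $\Phi$, and $P=f\mu_\lambda$.

**Claim 3.10** *$\|f\|^2\le2^Z$.*

**Proof:** Consider the state in which all buyers are at stage 0 and the density is the normalized indicator of a sale. Its squared norm is at most $2^r$, and its value of $J$ is at most $2^r(1+1/K)^n\le2^{r+1}$. Thus $\Phi(\lambda,f)\le2r+1$.

We have $\|f\|\ge1$ and $\kappa\sum_j\lambda_j\le\kappa n^{33}=2\log K$. Hence $\log J(f)\le2r+1+2\log K$. Since $J(f)\ge K^{-n}\|f\|^2$,
$$\log\|f\|^2\le(n+2)\log K+2r+1=O(nr\log n)\le Z.\qquad\square$$

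By Cauchy–Schwarz, $P(E)\le\|f\|\sqrt{\mu_\lambda(E)}$. This proves the second part of Lemma 3.9, and the first holds by definition. For the third part we use two consequences of minimality.

**Claim 3.15** *No state $(\lambda',f')$ with $J(f')\le8n^6J(f)$ satisfies either of the following:*

- *(a) $\sum_j\lambda'_j>\sum_j\lambda_j$ and $\|f'\|^2\le Kn^6\|f\|^2$.*
- *(b) $\lambda'=\lambda$ and $\|f'\|^2\le8\delta n^6\|f\|^2$.*

**Proof:** In case (a), $\Phi$ changes by at most $2\log(8n^6)+\gamma\log K-\kappa$. In case (b), it changes by at most $2\log(8n^6)-\gamma r/2$. Both quantities are negative. □

**Claim 3.16 (Redrawing)** *Let $P(G)\ge n^{-3}$, and let $\lambda'$ differ from $\lambda$ at most in coordinate $j$. Suppose that from every $\omega\in G$, redrawing $F_j$ at stage $\lambda'_j$ gives a sale under $\lambda'$ with probability at least $q\ge1/K$. Then there is a state $(\lambda',f')$ with*
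$$J(f')\le2n^6J(f),\qquad\|f'\|^2\le\frac{n^6}q\,\|\mathbb E_j[f\mathbf 1_G]\|^2\le Kn^6\|f\|^2 .$$

**Proof:** Let $g=\mathbb E_j[f\mathbf 1_G]/P(G)$, and let $s$ be the probability of a sale after the redrawing. Neither depends on $F_j$, and $s\ge q$ wherever $g>0$. Put $f'=g\cdot\mathbf 1[\text{sale under }\lambda']/s$, with $f'=0$ where $g=0$. Then $0\le f'\le g/q$, and the average of $f'$ over the new $F_j$ is $g$. So $(\lambda',f')$ is a state.

For $j\notin Q$ we have $f'_Q=g_Q\le n^3f_Q$. Moreover, $f'_{Q+j}$ is at most $g_Q/q$ and averages to $g_Q$, so
$$\|f'_{Q+j}\|^2\le\|g_Q\|^2/q\le Kn^6\|f_Q\|^2.$$
Summing with the weights $K^{-|Q|}$ and $K^{-|Q|-1}$ bounds $J(f')$. Taking $Q=N-j$ bounds $\|f'\|^2$. □

Define the *list* of buyer $j$ by
$$\mathcal L_j=\{T\text{ eligible}:\ w_j(X)+\psi(|X\triangle T|)>\pi_j(X)\text{ for some }X\subseteq A_j\}.$$
The list does not depend on $F_j$ or on $\rho_j$. If one of its members is active, then $u_j>0$ and there is a sale.

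Call $j$ *critical* if he is major and
$$u_j>0,\qquad w_j(X_j)\le\pi_j(X_j),\qquad\rho_j|\mathcal L_j|\le2^{-r}.$$
Such a buyer profits only because of a bonus, and he was unlikely to have a useful one.

**Claim 3.17** *For every $j$, $P(j\text{ is major but not critical})\le3n^{-3}$.*

**Proof:** We bound the probability that each condition fails by $n^{-3}$.

Suppose that $X_j\ne\emptyset$ and $u_j=0$. Since $v_j(X_j)=v_j(S_j)$ and prices are monotone, $v_j(X_j)\ge\pi_j(X_j)$. Any larger $\xi_j$ would then give $u_j>0$. So with everything else fixed, at most one value of $\xi_j$ leads to this event. Its probability is at most $2^{-2Z}$ under $\mu_\lambda$, and at most $n^{-3}$ under $P$.

Next, let $G$ be the event that $j$ is major and $w_j(X_j)>\pi_j(X_j)$. Starting from a profile in $G$, move $j$ to stage $(a_j+1,0)$ and redraw his marks. The old set $X_j$ is eligible, and becomes active with probability at least $\rho_0/2=1/K$. Its new value is then $w_j(X_j)-d|X_j|+r^2\ge w_j(X_j)$, which exceeds its price. So there is a sale. If $P(G)\ge n^{-3}$, Claim 3.16 contradicts Claim 3.15(a).

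Finally, let $G$ be the event $\rho_j|\mathcal L_j|>2^{-r}$. If $G$ is nonempty then $c_j<c^*$, because $|\mathcal L_j|\le2^m$. Move $j$ to stage $(a_j,c_j+1)$, which leaves the list unchanged. By Claim 3.7, a redrawing gives a sale with probability at least $2^{-2r}/4\ge1/K$. As before, $P(G)<n^{-3}$. □

A critical buyer has $v_j(X_j)>\pi_j(X_j)\ge w_j(X_j)$. Hence he has a unique active mark $T_j$ with $|X_j\triangle T_j|<r$, and $T_j\in\mathcal L_j$. In particular $F_j$ meets $\mathcal L_j$. So, with everything but $F_j$ fixed, $j$ is critical with probability at most $2^{-r}$ under $\mu_\lambda$. By Cauchy–Schwarz,
$$\|\mathbb E_j\phi\|^2\le2^{-r}\|\phi\|^2\quad\text{for every }\phi\text{ that vanishes unless }j\text{ is critical.}\tag{1}$$

For $i\ne j$, define the following probabilities over $F_j$ under $\mu_\lambda$, with everything else fixed:
$$q_{ij}=\Pr[u_i>0],\qquad q_{ij}(T)=\Pr[u_i>0\mid T\in F_j].$$
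The next two claims show that $q_{ij}$ is usually small, while $q_{ij}(T_j)$ is usually larger.

**Claim 3.18** *The event $G$ that $j$ is critical and $q_{ij}\ge\delta/2$ has $P(G)<n^{-3}$.*

**Proof:** Otherwise, since $u_i>0$ implies a sale, Claim 3.16 applies with $\lambda'=\lambda$ and $q=\delta/2$. By (1), the new state has $\|f'\|^2\le(2n^6/\delta)\,2^{-r}\|f\|^2=2\delta n^6\|f\|^2$. This contradicts Claim 3.15(b). □

**Claim 3.19** *The event $G$ that $j$ is critical, $u_i>0$ and $q_{ij}(T_j)<\delta$ has $P(G)<n^{-3}$.*

**Proof:** Suppose otherwise. We keep the mark $T_j$ and redraw the other marks of $j$. Write $\rho=\rho_j$, and let
$$\phi=f\mathbf 1_G/P(G)\le n^3f,\qquad\phi^T=\phi\cdot\mathbf 1[T_j=T],\qquad g^T=\mathbb E_j[\phi^T\mid T\in F_j].$$
Then $\sum_T\rho g^T=\mathbb E_j\phi$. Also, $g^T$ vanishes unless $T\in\mathcal L_j$ and $q_{ij}(T)<\delta$. Summing over eligible $T$, define
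$$f'=\sum_Tg^T\,\frac{\mathbf 1[T\text{ is active for }j]}{\Pr[T\text{ is active for }j\mid T\in F_j]},\qquad \tilde f=\sum_Tg^T\,\mathbf 1[T\in F_j],$$
where the probability is over $F_j$. We have $\mathbb E_jf'=\mathbb E_j\phi$, and $f'$ vanishes unless a member of $\mathcal L_j$ is active. So $(\lambda,f')$ is a state. By Claim 3.7, $f'\le2\tilde f$.

Let $j\notin Q$. Then $f'_Q=\phi_Q$. Since the events $T\in F_j$ are independent,
$$\|\tilde f_{Q+j}\|^2\le\|\phi_Q\|^2+\sum_T\rho\,\|g^T_Q\|^2.\tag{2}$$
Now $g^T_Q=\mathbb E_j[\phi^T_{Q+j}\mid T\in F_j]$, so Jensen's inequality gives $\rho\|g^T_Q\|^2\le\|\phi^T_{Q+j}\|^2$. The functions $\phi^T_{Q+j}$ are nonnegative and sum to $\phi_{Q+j}$. Hence the sum in (2) is at most $\|\phi_{Q+j}\|^2$. The first term is also at most $\|\phi_{Q+j}\|^2$, by Jensen's inequality. It follows that $\|f'_{Q+j}\|^2\le8\|\phi_{Q+j}\|^2$, and so $J(f')\le8n^6J(f)$.

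For $Q=N-j$ we can do better. By (1), the first term of (2) is at most $2^{-r}\|\phi\|^2$. Since $\phi^T$ vanishes unless $u_i>0$, Cauchy–Schwarz gives
$$(g^T)^2\le q_{ij}(T)\,\mathbb E_j[(\phi^T)^2\mid T\in F_j].$$
We have $q_{ij}(T)<\delta$ wherever $g^T\neq0$, so the sum in (2) is at most $\delta\|\phi\|^2$. Thus $\|f'\|^2\le4(2^{-r}+\delta)\|\phi\|^2\le8\delta n^6\|f\|^2$, contradicting Claim 3.15(b). □

We can now finish the proof of Lemma 3.9. The events in the last three claims have total probability at most $(3n+2n^2)n^{-3}\le1/2$. Outside them every major buyer is critical, and any two major buyers $i,j$ satisfy $q_{ij}<\delta/2$ and $q_{ij}(T_j)\ge\delta$. For fixed $\omega_i$, the event $u_i>0$ is determined by the sketch of $i$. Therefore $T_j$ influences $i$. □

## 3.4 The Separation Lemma

**Lemma 3.20 (Separation)** *Let $\lambda$ and $P$ be as in Lemma 3.9. Some profile in the support of $P$ has $\sum_{i\in N}v_i(S_i)<26m^2$.*

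This profile is a sale, so the lemma contradicts our assumption on the auction and proves Theorem 3.1.

Let $\mathcal I_{j\to i}$ be the set of marks in $F_j$ that influence $i$. It does not depend on $\omega_i$. Put $L=2^{5Z}$.

**Claim 3.21** *For every fixed $\omega_{-i,-j}$, the expected size of $\mathcal I_{j\to i}$ under $\mu_\lambda$ is at most $L$.*

**Proof:** Fix $A_j$ and $\xi_j$ as well. If $T$ influences $i$, then by Pinsker's inequality the mutual information between the sketch of $i$ and $\mathbf 1[T\in F_j]$ is at least $\rho_j\delta^2/2$. These indicators are independent, and by Lemma 3.4 the sketch has entropy at most $2^{4Z}$. So at most $2^{4Z+r+1}/\rho_j\le L/\rho_j$ bundles influence $i$. Each is a mark with probability $\rho_j$. □

Let $\zeta=m/n^3$. Call a pair of bundles $(T,T')$ *nearly disjoint* if $|T\cap T'|\le2r$. A set $U$ *separates* the pair if $|T\setminus U|\le\zeta$ and $|T'\cap U|\le\zeta$. The following claim is in the spirit of the analysis of set disjointness under product distributions [3], and its proof uses dependent random choice [16].

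**Claim 3.22** *For any two distributions $\sigma,\sigma'$ on bundles, there is a family $\mathcal U$ of at most $2^{13n^3Z}$ sets with the following property. The nearly disjoint pairs that no member of $\mathcal U$ separates have measure at most $\varepsilon=2^{-12Z}$ under $\sigma\times\sigma'$.*

**Proof:** We add sets one at a time. Let $\mathcal B$ be the set of nearly disjoint pairs that are not yet separated, and suppose that its measure exceeds $\varepsilon$. Let $k=n^3$, and draw $T'\sim\sigma'$ and $T_0,\dots,T_k\sim\sigma$ independently. By Jensen's inequality, all the pairs $(T_t,T')$ lie in $\mathcal B$ with probability at least $\varepsilon^{k+1}$.

The sets $T_t\setminus\bigcup_{s\ne t}T_s$ are disjoint, so one of them has at most $m/k=\zeta$ items. By symmetry, with probability at least $\varepsilon^{k+1}/(k+1)$, all the pairs lie in $\mathcal B$ and the set with $t=0$ is this small. In that case $U=T_1\cup\dots\cup T_k$ separates $(T_0,T')$, because $|T'\cap U|\le2rk\le\zeta$.

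The set $U$ is independent of $(T_0,T')$. So some fixed $U$ separates a part of $\mathcal B$ of measure at least $\varepsilon^{k+1}/(k+1)$, and we add it to $\mathcal U$. The process stops within $(k+1)\varepsilon^{-(k+1)}\le2^{13n^3Z}$ steps. □

Fix $i<j$ and $\omega_{-i,-j}$. Under $\mu_\lambda$, the families $\mathcal I_{i\to j}$ and $\mathcal I_{j\to i}$ are now independent, as one depends only on $\omega_i$ and the other only on $\omega_j$. By Claim 3.21 there are distributions $\sigma,\sigma'$ such that, for all $T$,
$$\Pr[T\in\mathcal I_{i\to j}]\le L\sigma(T),\qquad\Pr[T\in\mathcal I_{j\to i}]\le L\sigma'(T).$$
Let $\mathcal U_{ij}$ be the family that Claim 3.22 gives for them. It depends only on $\omega_{-i,-j}$.

Let $E_{ij}$ be the event that some nearly disjoint pair in $\mathcal I_{i\to j}\times\mathcal I_{j\to i}$ is separated by no member of $\mathcal U_{ij}$. By a union bound, $\mu_\lambda(E_{ij})\le L^2\varepsilon=2^{-2Z}$.

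A *region* of buyer $i$ is an intersection that uses at most one set for each $j\neq i$. That set is a member of $\mathcal U_{ij}$ if $j>i$, and the complement of a member of $\mathcal U_{ji}$ if $j<i$. The empty intersection is $M$. Let $E_i$ be the event that some region $Y$ of $i$ has
$$|A_i\cap Y|>2|Y|/n+\zeta .$$

**Claim 3.23** $\mu_\lambda(E_i)\le2^{-2Z}$.

**Proof:** The collection of regions of $i$ does not depend on $\omega_i$. It has at most $(2^{13n^3Z}+1)^n\le2^{14m/n^4}$ members. For each of them, the displayed inequality holds with probability at most $e^{-m/n^3}$. The claim follows because $2Z\le2m/n^8$. □

**Proof of Lemma 3.20:** There are at most $n^2$ events $E_{ij}$ and $E_i$, and each has probability at most $n^{-3}$ under $P$. So some profile in the support of $P$ avoids all of them and has the property in the third part of Lemma 3.9. Fix this profile.

Let $i<j$ be major. Since $X_i$ and $X_j$ are disjoint,
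$$|T_i\cap T_j|\le|T_i\setminus X_i|+|T_j\setminus X_j|<2r.$$
Also $(T_i,T_j)\in\mathcal I_{i\to j}\times\mathcal I_{j\to i}$. Hence some $U\in\mathcal U_{ij}$ separates this pair. Assign $U$ to $i$ and $M\setminus U$ to $j$.

For each major buyer $i$, let $Y_i$ be the intersection of the sets assigned to him. The sets $Y_i$ are pairwise disjoint regions, and $|T_i\setminus Y_i|\le(n-1)\zeta$. Since $T_i\subseteq A_i$,
$$|X_i|\le r+(n-1)\zeta+|A_i\cap Y_i|\le r+n\zeta+2|Y_i|/n .$$
A buyer with $a_i<a^*$ who is not major has $|X_i|<r$. Therefore
$$\sum_{i:\,a_i<a^*}|X_i|\le nr+n^2\zeta+2m/n\le4m/n .$$

Every buyer has $v_i(S_i)\le(h_i+1)|X_i|+r^2$. The buyers with $a_i=a^*$ have $h_i+1\le4m+d\le5m$, and together receive at most $m$ items. We conclude that
$$\sum_{i\in N}v_i(S_i)\le(5nm+1)\frac{4m}n+5m^2+nr^2<26m^2.\qquad\square$$

# 4 Gains from Trade, Global Reserves and Subsidies

All mechanisms in this section are universally truthful and individually rational, and have communication at most $2^Z$.

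**Theorem 4.1** *On the instance of Theorem 3.2, a budget balanced mechanism obtains at most a $3n2^{-r}$ fraction of the optimal expected gains from trade.*

**Proof:** Without a sale the gains are not positive, and with a sale they are at most $nB$. So their expectation is at most $2^{-r}\cdot6n^2m^2$. The optimal expected gains are at least $3nm^2-52m^2\ge2nm^2$. □

For $n=\lfloor m^{1/45}\rfloor$ this fraction is below $2^{-m^{3/4}}$.

**Theorem 4.2** *Let $R=26m^2$. If an auction raises at least $R$ in every sale, then on some profile with optimal welfare at least $nR/13$ it sells with probability at most $4\cdot2^{-r}$.*

**Proof:** By individual rationality every sale has value at least $R$. By Theorem 3.1, the auction sells with probability at most $2^{-r}$ under $\mathcal D^n$. Profiles with optimal welfare at least $2nm^2=nR/13$ have probability at least $1/4$, and the theorem follows by averaging over them. □

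The bound also survives a large subsidy. For $\beta\ge1$, call a mechanism *$\beta$-balanced* if the buyers always pay at least a $1/\beta$ fraction of what the seller receives.

**Theorem 4.3** *There is a subadditive seller for which, with buyers drawn from $\mathcal D$, every $\beta$-balanced mechanism has approximation ratio greater than $n/(18\beta)$.*

**Proof:** Multiply the seller's valuation in Theorem 3.2 by $\beta$. The buyers still pay at least $26m^2$ in every sale. So Theorem 3.1 applies, and the expected welfare is at most $53\beta m^2$. □

# 5 Upper Bounds

The following consequences of known mechanisms show that Theorem 3.2 is tight in $n$, and that it needs the combination of its assumptions. Consider one seller with a known valuation, and $n$ submodular buyers with independent priors.

**Proposition 5.1** *There are individually rational mechanisms with the following properties.*

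1. *Truthful, budget balanced, polynomial communication, and ratio $n+1$.*
2. *Truthful, budget balanced, and ratio $H_n+2$.*
3. *Budget balanced, polynomial communication, and ratio 3.*
4. *Truthful, polynomial communication, and ratio 3.*

**Proof:** Let $R=v_0(M)$, and let $W$ be the optimal welfare of the buyers alone. The optimum is at most $R+W$. In each mechanism, the seller either keeps $M$ or gives it up for a payment of $R$.

For the first, sell $M$ in a second-price auction with reserve $R$. The welfare is $\max_{i\ge0}v_i(M)$.

The second is the auction with a global reserve of [4]; see also the potential mechanism of [9]. Choose an allocation to the buyers that maximizes $\sum_iv_i(S_i)-H_kR$, where $k$ is the number of nonempty bundles and $H_0=0$. Charge the VCG payments for this objective. Each winner pays at least $(H_k-H_{k-1})R=R/k$, so the budget is balanced. The welfare is at least $\max\{R,\,W-H_nR\}$.

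For the third, the greedy algorithm of [20] finds an allocation of value at least $W/2$. Use it if its value is at least $R$, and charge the buyers their values.

For the fourth, use the theorem of Feldman, Gravin and Lucier [15]: for independent XOS buyers, there are item prices at which a sequential sale has expected welfare at least $\mathbb EW/2$. Run this sale if $\mathbb EW/2\ge R$, and otherwise do not trade. □
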